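\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fL}{\mathfrak L}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Riemannian Submersions onto Symmetric Spaces of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M=G/K$ be a simply connected symmetric space of compact type with no factor of rank one. We prove that every Riemannian submersion from a closed manifold of nonnegative sectional curvature onto $M$ has a finite-dimensional holonomy group, and is the homogeneous bundle defined by an action of $K$ on the fiber. Nothing is assumed about the fibers. In particular, when $M$ is a Lie group, every such submersion is a trivial bundle.
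\end{abstract}

\maketitle
\setcounter{section}{1}

Our subject is the topology of Riemannian submersions with nonnegatively curved total space. We show that when the base is a symmetric space without factors of rank one, such a submersion is associated to the canonical principal bundle of the base. Its structure group, which to begin with is the whole diffeomorphism group of the fiber, therefore reduces to a compact Lie group.

Cheeger and Gromoll \cite{CG} asked which vector bundles over a closed nonnegatively curved manifold carry complete metrics of nonnegative curvature. The corresponding question for compact fibers is this: given a closed nonnegatively curved manifold $M$, which smooth bundles $N\to M$ can be made into Riemannian submersions with $\sec_N\ge0$? When $M$ is flat, Walschap showed that the submersion is locally a metric product \cite{Wa}. The obstructions of \"Ozaydin and Walschap \cite{OW} and of Belegradek and Kapovitch \cite{BK} likewise come from an infinite fundamental group. Simply connected bases can be far more accommodating: every linear sphere bundle over $S^4$ occurs for a suitable metric on $S^4$ \cite{GZ}. In these examples, and in the standard ones obtained as quotients of products, the structure group is a compact Lie group by construction. We prove that over a symmetric space of higher rank the curvature forces this.

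Recall that a Riemannian submersion $\pi:N\to M$ with $N$ closed is a fiber bundle, and that lifting a path of $M$ horizontally gives a diffeomorphism between the fibers over its endpoints. The loops at a point $o$ give the \emph{holonomy group} $\Hol(\pi)$, a group of diffeomorphisms of $F=\pi^{-1}(o)$. If the fibers are totally geodesic, it acts by isometries. In general it is infinite-dimensional. We refer to \cite{GW} for these facts and for O'Neill's formulas.

Throughout, $M=G/K$ is a simply connected symmetric space of compact type, $G$ is the universal cover of its connected isometry group, and $o$ is the identity coset. Thus $G$ is compact and semisimple, and $K$ is connected. We write $\fg=\fk\oplus\fm$ for the Cartan decomposition.

\begin{definition}
A smooth bundle over $M$ is \emph{homogeneous} if it is isomorphic to $G\times_KF\to G/K$ for some smooth action of $K$ on its fiber $F$.
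\end{definition}

The holonomy will be described by means of the twisted current algebra
\[
\fL=\fk\oplus\fm s\oplus\fk s^2\oplus\fm s^3\oplus\cdots\ \subset\ \fg\otimes\R[s].
\]

\begin{mainthm}
Suppose that $M$ has no de Rham factor of rank one. Let $\pi:N\to M$ be a smooth Riemannian submersion, where $N$ is a closed connected manifold of nonnegative sectional curvature. Then:
\begin{enumerate}
\item $\Hol(\pi)$ is a connected finite-dimensional Lie group acting smoothly on the fiber $F$, and its Lie algebra is a quotient of $(s^2-1)\fL$.
\item There is a homomorphism $\rho:K\to\Hol(\pi)$ such that $\pi$ is isomorphic to the homogeneous bundle $G\times_\rho F\to M$.
\end{enumerate}
\end{mainthm}

\begin{corollary}
Let $L$ be a compact simply connected Lie group with a bi-invariant metric and no $SU(2)$ factor. Every Riemannian submersion from a closed nonnegatively curved manifold onto $L$ is a trivial bundle.
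\end{corollary}

\begin{corollary}
Let $M$ and $N$ be as in the Main Theorem, let $B$ be any closed Riemannian manifold, and let $\pi:N\to M\times B$ be a Riemannian submersion. Then $K$ acts on $F=\pi^{-1}(\{o\}\times B)$, preserving each fiber of $F\to B$, and $\pi$ is isomorphic to $G\times_KF\to M\times B$. If $M$ is a Lie group, then $\pi$ is pulled back from $B$.
\end{corollary}

The closest earlier result that we know is that of Guijarro, Sadun and Walschap \cite{GSW}: a Riemannian vector bundle over $M$ whose curvature is parallel is associated to $G\to G/K$. Our last step, in which a Lie algebra of vector fields on a bundle is integrated and the resulting group is restricted to $K$, is the technique of their proof. Here the connection is not linear, and its curvature need not be parallel. What we know about it is that it is flat over every flat of $M$. This is a familiar consequence of O'Neill's formula; see \cite{PW} for more on flats and submersions. The following algebraic fact, proved in \S4, makes it useful.

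\begin{theorem}\label{pres}
Suppose that $M$ has no factor of rank one. Then the positive part $\fn=\fm s\oplus\fk s^2\oplus\cdots$ of $\fL$ is the quotient of the free Lie algebra on the vector space $\fm$ by the relations
\[
[X,Y]=0\quad\text{for all }X,Y\in\fm\text{ that commute in }\fg.
\]
\end{theorem}

Two examples show the roles of the hypotheses. First, consider the Hopf fibration $S^3\to S^2$. Tilt its horizontal distribution slightly, and change the metric so that the projection is still a Riemannian submersion. The curvature stays positive. The tilt can be chosen so that the curvature of the connection takes infinitely many linearly independent values among the vector fields on the circle, and then the holonomy is not a Lie group. Factors of rank one must therefore be excluded.

Second, let $L$ be a compact simple Lie group and $t$ a nonconstant function on $S^1$. On the trivial bundle over $L$ with fiber $L\times S^1$, declare the vector fields $(X,tX,0)$ to be horizontal, where $X$ is left-invariant. This connection is flat over every flat of $L$. Its curvature is $(t^2-t)[X,Y]$, and these fields generate an infinite-dimensional Lie algebra. So the curvature of $N$ has to be used a second time, beyond O'Neill's formula.

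The proof runs as follows. We pull $N$ back to a bundle $P$ over $G$. By Theorem \ref{pres}, the horizontal lifts of geodesics generate an action of $\fL$ on $P$ by vector fields. At any one point of $P$, an ideal $p(s^2)\fL$ of finite codimension vanishes to first order. The polynomial $p$ does not change along horizontal curves, although, as in the second example, it could change in other directions. Wilking's theory of dual foliations \cite{Wi} shows that in nonnegative curvature it does not. Hence a finite-dimensional Lie group acts on $P$, and a maximal compact subgroup of it contains both $K$ and a copy of $G$. Comparing the two yields $\rho$.

In \S2 we construct the action of $\fL$ and study it pointwise. In \S3 we prove the Main Theorem and its corollaries. Theorem \ref{pres} is proved in \S4, independently of the other sections. In \S5 we give some applications and point out what remains open.

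\section{Local properties of the horizontal distribution}

In this section and the next, $\pi:N\to M$ is as in the Main Theorem. Let
\[
P=\{(g,y)\in G\times N:\ \pi(y)=gK\}.
\]
This is a closed connected manifold. The group $K$ acts freely on it by $(g,y)k=(gk,y)$, with quotient $N$. The projection $q:P\to G$ is a bundle whose fiber over the identity we identify with $F$.

For $Z\in\fk$, let $\hat Z$ be the vector field on $P$ with flow $(g,y)\mapsto(g\exp tZ,y)$. For $X\in\fm$, let $\hat X$ be the vector field with flow
\begin{equation}\label{flow}
(g,y)\longmapsto(g\exp tX,\ c(t)),
\end{equation}
where $c$ is the horizontal lift, starting at $y$, of the geodesic $g\exp(tX)K$. These fields depend linearly on $Z$ and $X$, and are $q$-related to the corresponding left-invariant fields on $G$.

\begin{proposition}\label{hom}
There is a Lie algebra homomorphism $\zeta\mapsto\hat\zeta$ from $\fL$ to the vector fields on $P$ that sends $Z\in\fk$ to $\hat Z$ and $Xs\in\fm s$ to $\hat X$. The field $\hat\zeta$ is $q$-related to the left-invariant field $\zeta(1)\in\fg$.
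\end{proposition}

\begin{proof}
The map $Z\mapsto\hat Z$ is a homomorphism, being the derivative of a right action. An element $k\in K$ carries $\hat X$ to $\widehat{\Ad_{k^{-1}}X}$, so that
\begin{equation}\label{equi}
[\hat Z,\hat X]=\widehat{[Z,X]}.
\end{equation}
Suppose that $X,Y\in\fm$ are linearly independent and commute. Then $\tau(u,v)=g\exp(uX+vY)K$ is a totally geodesic flat in $M$. For orthonormal horizontal vectors $x,x'$ lying over a tangent plane of $\tau$, O'Neill's formula reads $0=\sec_N(x,x')+3|A_xx'|^2$. Hence $A_xx'=0$, and the pullback of the connection by $\tau$ is flat. Over $g\exp(\R X+\R Y)$, the fields $\hat X$ and $\hat Y$ are the horizontal lifts of $\partial_u$ and $\partial_v$ for this pullback. Therefore $[\hat X,\hat Y]=0$.

By Theorem \ref{pres}, $Xs\mapsto\hat X$ extends to a homomorphism on $\fn$. By \eqref{equi} it intertwines the actions of $\fk$ on the generators of $\fn$, and so on all of $\fn$. This gives the homomorphism on $\fL=\fk\ltimes\fn$. The last statement holds because it holds for the generators.
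\end{proof}

Let $R=\R[s^2]$; degrees of elements of $R$ will be counted in the variable $s^2$. The algebra $\fL$ is a free $R$-module and its bracket is $R$-bilinear. We fix an $R$-basis $\{e_a\}$ consisting of a basis of $\fk$ and a basis of $\fm s$. For $z\in P$, define the ideal
\[
I_z=\{p\in R:\ \text{the 1-jet of }\widehat{p\zeta}\text{ at }z\text{ vanishes for all }\zeta\in\fL\}.
\]

\begin{lemma}\label{bound}
There is an integer $D$ such that each $I_z$ contains a nonzero polynomial of degree at most $D$.
\end{lemma}

\begin{proof}
Let $d$ be the dimension of the space of 2-jets of vector fields at a point of $P$. For each $a$, there is a nonzero $p_a\in R$ of degree at most $d$ such that $\widehat{p_ae_a}$ has vanishing 2-jet at $z$. The bracket of this field with any other has vanishing 1-jet at $z$. So the elements of $p_a[e_a,\fL]$ have vanishing 1-jet at $z$, and hence so do those of $\big(\prod_ap_a\big)[\fL,\fL]$. Since $[\fm,\fm]=\fk$ and $[\fk,\fm]=\fm$, we have $[\fL,\fL]\supset s^2\fL$. Thus $s^2\prod_ap_a\in I_z$.
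\end{proof}

The next lemma would be immediate for real-analytic data. In the smooth case it depends on the uniform bound just obtained.

\begin{lemma}\label{const}
Let $\xi$ belong to $\fk$ or to $\fm s$. Then $I_z$ is constant along the integral curves of $\hat\xi$.
\end{lemma}

\begin{proof}
Let $\phi_t$ be the flow of $\hat\xi$, and fix $z$. Write $I_t$ for the ideal at $\phi_t(z)$, and $p_t$ for its monic generator. Let $\lambda_t(\zeta)$ be the 1-jet at $z$ of $\phi_t^*\hat\zeta$. Then $p\in I_t$ if and only if $\lambda_t(p\fL)=0$, and
\begin{equation}\label{ode}
\frac d{dt}\lambda_t(\zeta)=\lambda_t([\xi,\zeta]).
\end{equation}
Every polynomial is congruent modulo $p_t$ to one of degree less than $D$. So $I_t$ is the kernel of the linear map
\[
T_t(p)=\big(\lambda_t(p\,s^{2i}e_a)\big)_{a,\ 0\le i<D},
\]
which depends smoothly on $t$.

Let $m$ be the maximum of $\deg p_t$ over $t\in\R$. The degree equals $m$ exactly when $T_t$ is injective on the polynomials of degree less than $m$. The set $U$ where this happens is therefore open, and on $U$ the coefficients of $p_t$ are smooth functions of $t$. Differentiating $\lambda_t(p_t\zeta)=0$ and using \eqref{ode}, we get
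\[
0=\lambda_t(\dot p_t\zeta)+\lambda_t(p_t[\xi,\zeta])=\lambda_t(\dot p_t\zeta),\qquad\zeta\in\fL.
\]
Thus $\dot p_t$ is an element of $I_t$ of degree less than $m$, and so it is zero.

Let $J$ be a component of $U$, let $p$ be the constant value of $p_t$ on $J$, and pick $t_0\in J$. By continuity, $\lambda_t$ factors through the finite-dimensional algebra $\fL/p\fL$ for all $t$ in the closure of $J$. There \eqref{ode} gives $\lambda_t=\lambda_{t_0}\circ e^{(t-t_0)\ad\xi}$. The exponential is an $R$-linear automorphism of $\fL/p\fL$, so $I_t=I_{t_0}$ on the closure of $J$. Hence $J$ is closed, and $J=\R$.
\end{proof}

\section{The global structure of $N$}

The \emph{dual leaf} through a point of $N$ is the set of points that can be joined to it by piecewise smooth horizontal curves. It is an immersed submanifold, whose tangent spaces contain the horizontal spaces and the values of the tensor $A$ on pairs of horizontal vectors. Its preimage in $P$ is an orbit, in the sense of \cite{Su}, of the flows of the fields $\hat Z$ and $\hat X$. We use two theorems of Wilking \cite{Wi} about complete manifolds of nonnegative curvature.

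\begin{enumerate}
\item[(W1)] For a Riemannian submersion of a closed manifold, the dual leaves are complete and form a singular Riemannian foliation. In particular, a geodesic that is normal to one dual leaf is normal to all the dual leaves that it meets.
\item[(W2)] Let $\Lambda$ be a space of normal Jacobi fields along a complete geodesic, of dimension $\dim N-1$, with $\langle J_1',J_2\rangle=\langle J_1,J_2'\rangle$ for all $J_1,J_2\in\Lambda$. Then $\Lambda$ is the direct sum of the span of its fields that vanish somewhere and the subspace of its parallel fields.
\end{enumerate}

The following consequence is also due to Wilking. We include the argument because we need the statement in this exact form.

\begin{lemma}\label{exp}
Let $h_t$ be the diffeomorphisms between fibers obtained by lifting a geodesic of $M$ horizontally. Let $v$ be a vector normal to a dual leaf, at a point of the initial fiber. Then $dh_t(v)$ is normal to the same leaf, $\exp v$ lies in the initial fiber, and
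\[
h_t(\exp v)=\exp(dh_t(v)).
\]
\end{lemma}

\begin{proof}
Let $y$ be the foot point of $v$, let $\mathcal D$ be the dual leaf, and put $c(t)=h_t(y)$. Let $\Lambda$ consist of the normal Jacobi fields along $c$ that come from geodesics leaving the fiber through $y$ orthogonally. It satisfies the hypothesis of (W2), and contains $J_w(t)=dh_t(w)$ for every vertical $w$ at $y$.

The geodesics in these variations are horizontal. So if $J\in\Lambda$ vanishes at $t_0$, then $J'(t_0)$ is horizontal, and $J$ is also the variation field of a family of horizontal geodesics through $c(t_0)$. In particular, $J$ is tangent to $\mathcal D$. Moreover, $J$ is orthogonal to every parallel field $J_1\in\Lambda$, since $\langle J,J_1\rangle'=\langle J,J_1'\rangle=0$.

By (W2) we can thus write $J_v=J_0+J_1$, with $J_1$ parallel and $J_0$ tangent to $\mathcal D$ and orthogonal to $J_1$. Then $|J_0(0)|^2=\langle v,J_0(0)\rangle=0$. It follows that $J_v'(0)=J_0'(0)$ is horizontal. But for horizontal $x$,
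\[
\langle J_v'(0),x\rangle=-\langle v,A_{\dot c(0)}x\rangle=0 .
\]
Hence $J_0=0$, and $J_v$ is parallel. If $w$ is vertical and tangent to $\mathcal D$, then $\langle J_v,J_w\rangle'=\langle J_v',J_w\rangle=0$, so $J_v$ stays normal to $\mathcal D$. Since $J_v$ is a parallel Jacobi field, the plane spanned by $\dot c$ and $J_v$ has zero curvature. Zero is the minimum of the sectional curvature, and so $R^N(\dot c,J_v)J_v=0$.

By (W1), the geodesic $\gamma(r)=\exp(rv)$ is everywhere normal to the dual leaves. It is therefore vertical, and the above applies to each $\dot\gamma(r)$. For $f(r,t)=h_t(\gamma(r))$ we obtain
\[
\nabla_tf_r=0,\qquad\nabla_t\nabla_rf_r=R^N(f_t,f_r)f_r=0 .
\]
Since $\nabla_rf_r=0$ at $t=0$, each curve $h_t\circ\gamma$ is a geodesic.
\end{proof}

\begin{proposition}\label{finite}
There is a nonzero $p\in R$ such that $\hat\zeta=0$ for all $\zeta\in p\fL$. Thus the fields $\hat\zeta$ form a finite-dimensional Lie algebra.
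\end{proposition}

\begin{proof}
By Lemma \ref{bound} we can choose a nonzero $p$ for which the set $C=\{z\in P:p\in I_z\}$ is not empty. This set is closed. We show that it is open; as $P$ is connected, this will prove the proposition.

Let $z\in C$, and let $Q\subset P$ be the preimage of the dual leaf $\mathcal D$ through the image of $z$. By Lemma \ref{const}, $Q\subset C$. Let $\nu$ be the pullback to $Q$ of the normal bundle of $\mathcal D$. Its elements are pairs $(g,v)$ with $v$ vertical, so we may regard $\nu$ as an immersed submanifold of $TP$. Define
\[
E:\nu\to P,\qquad E(g,v)=(g,\exp v).
\]
The differential of $E$ is invertible along the zero section, so $E(\nu)$ contains a neighborhood of $z$.

For a vector field $V$ on $P$, let $V^T$ be the field on $TP$ whose flow is the differential of the flow of $V$. The map $V\mapsto V^T$ preserves brackets, and $V^T$ vanishes on the tangent space at any point where the 1-jet of $V$ vanishes. For $X\in\fm$, Lemma \ref{exp} says that $\hat X^T$ is tangent to $\nu$ and is $E$-related to $\hat X$. The same is evident for $\hat Z$, $Z\in\fk$. Taking brackets, it holds for every $\hat\zeta$, $\zeta\in\fL$.

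Now let $\zeta\in p\fL$. The 1-jet of $\hat\zeta$ vanishes along $Q$, so $\hat\zeta^T$ vanishes on $\nu$. Hence $\hat\zeta$ vanishes on $E(\nu)$, and $z$ is an interior point of $C$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Since $P$ is compact, the finite-dimensional Lie algebra of Proposition \ref{finite} integrates to an effective right action of a connected Lie group $\Gamma$ on $P$. This group contains $K$. Each of its elements covers a right translation of $G$, which defines a surjective homomorphism $e:\Gamma\to G$ that is the identity on $K$. Let $H$ be its kernel. It is connected because $G$ is simply connected. Its Lie algebra is the image of $(s^2-1)\fL$, the kernel of evaluation at $s=1$.

We claim that $\Hol(\pi)$ is the restriction of $H$ to $F$. Lift a loop at $o$ to a path $g(t)$ in $G$ with $g(0)=1$ and $g^{-1}\dot g=X(t)\in\fm$. Its endpoint is some $k\in K$. Let $l(t)\in\Gamma$ solve $l^{-1}\dot l=\widehat{X(t)}$ with $l(0)=1$. Then $l(1)k^{-1}$ lies in $H$, and by \eqref{flow} it acts on $F$ as the holonomy of the loop. Conversely, $\Gamma$ is generated by $K$ and the elements $\exp\hat X$, and $K$ permutes the latter by conjugation. So every element of $H$ has the form $\exp\hat X_1\cdots\exp\hat X_n\,k^{-1}$, and acts on $F$ as the holonomy of a closed broken geodesic. This proves (1).

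By Levi's theorem, the surjection from the Lie algebra of $\Gamma$ onto $\fg$ splits. Since $G$ is simply connected, there is a homomorphism $j:G\to\Gamma$ with $e\circ j=\mathrm{id}$. The maximal compact subgroups of a connected Lie group are connected and conjugate to one another, and every compact subgroup lies in one of them. So a maximal compact subgroup $U\supset K$ contains a conjugate of $j(G)$, and $e(U)=G$.

As $U$ is compact, the Lie algebra of $U\cap H$ has a complementary ideal in that of $U$, which $e$ maps isomorphically onto $\fg$. We may therefore choose $j$ so that $j(G)$ is a normal subgroup of $U$. Then $j(G)$ and $U\cap H$ are normal and intersect trivially, so that
\[
U=j(G)\times(U\cap H).
\]
For $k\in K$ write $k=j(k)\rho(k)$ accordingly. Then $\rho:K\to U\cap H$ is a homomorphism whose image commutes with $j(G)$.

The map
\begin{equation}\label{triv}
G\times F\to P,\qquad(g,y)\mapsto y\cdot j(g),
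\end{equation}
is a diffeomorphism over $G$. For $k\in K$,
\[
\big(y\cdot j(g)\big)\cdot k=\big(y\cdot\rho(k)\big)\cdot j(gk).
\]
So \eqref{triv} carries the action $(g,y)k=(gk,\,y\cdot\rho(k))$ to the given action of $K$ on $P$. Passing to quotients gives an isomorphism $G\times_\rho F\to N$ of bundles over $M$, which proves (2).
\end{proof}

For Corollary 1, write $L=G/K$ with $G=L\times L$ and $K$ the diagonal. The bundle $G\to G/K$ has a section, so all homogeneous bundles are trivial.

For Corollary 2, apply the Main Theorem to the composition $N\to M\times B\to M$. Its horizontal curves project to points of $B$. Hence $\Gamma$ preserves the map $P\to B$, and \eqref{triv} is compatible with the projections to $B$. If $M$ is a Lie group, a section of $G\to G/K$ identifies $G\times_KF$ with $M\times F$ over $M\times B$.

\section{The commutation relations}

In this section we prove Theorem \ref{pres}. Elements of different de Rham factors of $\fm$ commute, and $\fn$ is the direct sum of the algebras belonging to the factors. We may therefore assume that $M$ is irreducible, of rank at least two. There are two steps: the relations of $\fn$ are quadratic, and the quadratic relations come from flats.

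\begin{proposition}\label{quad}
The algebra $\fn$ is generated by $\fm s$, and its ideal of relations is generated by the kernel of the bracket $\Lambda^2\fm\to\fk$.
\end{proposition}

\begin{proof}
Generation follows from $[\fm,\fm]=\fk$ and $[\fk,\fm]=\fm$. Write $\fn=\mathfrak f/\mathfrak r$, with $\mathfrak f$ the free Lie algebra on $\fm s$. Then $H_2(\fn)=\mathfrak r/[\mathfrak f,\mathfrak r]$, so it is enough to show that $H_2(\fn\otimes\mathbb C)$ is concentrated in degree two.

By Kac's description of automorphisms of finite order (\cite[Ch.~8]{Ka}, \cite[X.5]{He}), $\fn\otimes\mathbb C$ is the part of positive degree in an affine Kac--Moody algebra. The grading gives the simple root $\alpha_i$ a degree $n_i\in\{0,1\}$. Call the node $i$ \emph{marked} if $n_i=1$. The possibilities are:
\begin{enumerate}
\item[(a)] an untwisted diagram with one marked node, of label 2;
\item[(b)] an untwisted diagram with two marked nodes, of label 1;
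\item[(c)] a diagram $X^{(2)}$ with one marked node, of label 1;
\item[(d)] if $M$ is a Lie group, an untwisted diagram with the affine node marked.
\end{enumerate}

The theorem of Garland and Lepowsky \cite{GL} gives $H_2(\fn\otimes\mathbb C)$ as a sum of irreducible modules over the part of degree zero. There is one for each element of length two in the Weyl group whose inversion set $\{\alpha_i,\,r_i\alpha_j\}$, $i\ne j$, consists of roots of positive degree, and it has $\alpha_i+r_i\alpha_j$ as an extreme weight. Here $r_i$ is the simple reflection, and $r_i\alpha_j=\alpha_j+|a_{ij}|\alpha_i$ with $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. So $i$ is marked, $n_j+|a_{ij}|\ge1$, and the module lies in degree
\[
1+n_j+|a_{ij}| .
\]
This exceeds two only if a marked node is joined to another marked node, or to a longer root, or if the diagram is $A_1^{(1)}$. The affine diagrams show that this happens only in the following cases:
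\begin{enumerate}
\item[(a)] the short node of $B_l^{(1)}$, and the neighbors of the end nodes of $C_l^{(1)}$, where $M=S^{2l}$ and $M=\mathbb{HP}^{l-1}$ respectively;
\item[(b)] two adjacent nodes of $A_l^{(1)}$, where $M=\mathbb{CP}^l$;
\item[(c)] an end node of $D_{l+1}^{(2)}$, where $M=S^{2l+1}$;
\item[(d)] the diagram $A_1^{(1)}$, where $M=S^3$.
\end{enumerate}
All of these spaces have rank one.
\end{proof}

When $M$ is a Lie group, the next lemma goes back to Kostant \cite{Ko}. We need it for real commuting pairs in an arbitrary symmetric space of higher rank.

\begin{lemma}\label{span}
The kernel of the bracket $\Lambda^2\fm\to\fk$ is spanned by the elements $X\wedge Y$ with $[X,Y]=0$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the $K$-module of 2-forms on $\fm$ that vanish on all commuting pairs. It contains the submodule $\mathcal V_0$ of the forms
\[
\omega_Z(X,Y)=\langle Z,[X,Y]\rangle=\langle[Z,X],Y\rangle,\qquad Z\in\fk,
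\]
where the inner product on $\fg$ is invariant. We must show that $\mathcal V=\mathcal V_0$.

Fix a maximal abelian subspace $\fa\subset\fm$, with centralizer $\fk_0$ in $\fk$. A \emph{wall} $w\subset\fa$ is the kernel of a restricted root. Let $\fk_w$ and $\fm_w$ be the sums of the root spaces in $\fk$ and $\fm$ of the roots with kernel $w$. Then
\[
\fk=\fk_0\oplus\bigoplus_w\fk_w,\qquad\fm=\fa\oplus\bigoplus_w\fm_w .
\]
For $H\in w$, the map $\ad H$ kills $\fk_w$ and $\fm_w$. For $H\in\fa\setminus w$, it maps each isomorphically onto the other. If $w\ne w'$, then $[\fk_w,\fm_{w'}]$ lies in the sum of the $\fm_{w''}$ with $w''\ne w,w'$.

Call $\omega\in\mathcal V$ \emph{reduced} if $\omega(\fa,\fm)=0$. Every $\omega\in\mathcal V$ vanishes on $\fa\times\fa$ and on each $w\times\fm_w$. So there are unique $Z_w\in\fk_w$ such that $\omega-\sum_w\omega_{Z_w}$ is reduced, and $Z_w$ is determined by the restriction of $\omega$ to $\fa\times\fm_w$.

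\emph{Step 1. If $\omega$ is reduced, then $\omega(\fm_w,\fm_{w'})=0$ for $w\ne w'$.} Let $X\in\fm_w$ and $Y\in\fm_{w'}$. Choose $H\in w'\setminus w$, and write $X=[Z,H]$ with $Z\in\fk_w$. The form $Z\cdot\omega$ belongs to $\mathcal V$, and $H$ commutes with $Y$. Hence
\[
0=\omega([Z,H],Y)+\omega(H,[Z,Y])=\omega(X,Y).
\]

Say that a reduced form is \emph{supported on $w$} if its kernel contains all $\fm_{w'}$ with $w'\ne w$.

\emph{Step 2. If $\omega$ is reduced and $Z\in\fk_w$, then $Z\cdot\omega-\omega_{Z'}$ is reduced and supported on $w$ for some $Z'\in\fk_w$.} For $H\in\fa$ we have $(Z\cdot\omega)(H,Y)=-\omega([Z,H],Y)$. By Step 1, this vanishes when $Y\in\fm_{w'}$ and $w'\ne w$. So a single term $\omega_{Z'}$, with $Z'\in\fk_w$, suffices to reduce $Z\cdot\omega$. Both $Z\cdot\omega$ and $\omega_{Z'}$ vanish on $\fm_{w'}\times\fm_{w'}$, because $[\fk_w,\fm_{w'}]$ has no component in $\fm_{w'}$. Now apply Step 1 to their difference.

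\emph{Step 3. A reduced form $\eta$ supported on $w$ is zero.} Let $Z\in\fk_{w'}$ with $w'\ne w$. Since $[Z,\fa]\subset\fm_{w'}\subset\ker\eta$, the form $Z\cdot\eta$ is already reduced, and by Step 2 it is supported on $w'$. It also vanishes on $\fm_{w'}\times\fm_{w'}$, again because $\fm_{w'}\subset\ker\eta$. So $Z\cdot\eta=0$, and $\ad Z$ preserves $\ker\eta$.

Put $\fq=\bigoplus_{w'\ne w}(\fk_{w'}\oplus\fm_{w'})$. This is the orthogonal complement of the centralizer of $w$ in $\fg$, and it is nonzero since the rank is at least two. The centralizer normalizes $\fq$, so $\fq+[\fq,\fq]$ is an ideal. This ideal is invariant under the Cartan involution, and by irreducibility it is all of $\fg$. Therefore
\[
\fm=(\fq\cap\fm)+[\fq\cap\fk,\ \fq\cap\fm]\subset\ker\eta .
\]

By Steps 2 and 3, each $\fk_w$ acts trivially on $\mathcal V/\mathcal V_0$. The $\fk_w$ generate an ideal of $\fk$, whose orthogonal complement is an ideal contained in $\fk_0$. That complement centralizes $\Ad_K\fa=\fm$, and so it is zero. Thus $K$ acts trivially on $\mathcal V/\mathcal V_0$, and $\mathcal V$ is spanned by $\mathcal V_0$ and by invariant forms. A nonzero invariant 2-form exists only if $M$ is Hermitian, and it is then $\omega_Z$ for some $Z$ in the center of $\fk$ \cite[Ch.~VIII]{He}. Hence $\mathcal V=\mathcal V_0$.
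\end{proof}

Proposition \ref{quad} and Lemma \ref{span} together prove Theorem \ref{pres}.

\section{Examples and applications}

\subsection*{A. Homogeneous bundles}
Suppose that $K$ acts by isometries on a closed nonnegatively curved manifold $F$. Give $G$ the bi-invariant metric that induces the metric of $M$. By O'Neill's formula, $G\times_KF$ is nonnegatively curved, and its projection to $M$ is a Riemannian submersion. So the conclusion of the Main Theorem cannot be narrowed: every homogeneous bundle whose fiber has an invariant metric of nonnegative curvature does occur.

If $K$ is semisimple and the dimension of $F$ is smaller than that of every nontrivial homogeneous space of $K$, then $\rho$ is trivial, and so is the bundle.

\subsection*{B. Bundles over Lie groups}
Let $f:SU(3)\to S^8$ have degree one. The pullback by $f$ of the Hopf fibration $S^{15}\to S^8$ has nonzero Euler class. By Corollary 1, no nonnegatively curved metric on its total space makes it a Riemannian submersion onto the bi-invariant $SU(3)$.

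The corollary also excludes bundles that are topologically trivial. For large odd $n$, Hatcher's construction gives a smooth $S^n$-bundle over $S^8$ that is trivial as a topological bundle, but whose higher Franz--Reidemeister torsion in $H^8(S^8;\R)$ is not zero \cite{Ig}. This class is natural, so the pullback by $f$ is nontrivial as a smooth bundle. Its total space is fiberwise homeomorphic to $SU(3)\times S^n$, yet it carries no submersion metric of nonnegative curvature over the bi-invariant metric.

\subsection*{C. The size of the holonomy}
The dimension of $\Hol(\pi)$ cannot be bounded in terms of $M$. Let $L$ be a compact simple Lie group with bi-invariant metric $g_0$, and choose $0=t_0<t_1<\dots<t_{n+1}=1$. Give the $i$-th factor of $L^{n+1}$ the metric $(t_i-t_{i-1})^{-1}g_0$. Then multiplication $L^{n+1}\to L$ is a Riemannian submersion. Along a horizontal lift of a curve $x$ in $L$, the partial products $x_i$ satisfy
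\[
\dot x_ix_i^{-1}=t_i\,\dot xx^{-1},\qquad1\le i\le n .
\]
Here $\fL$ is the algebra of polynomials with values in the Lie algebra of $L$, and the holonomy algebra is obtained by evaluating $(s^2-1)\fL$ at the $n$ distinct points $s=2t_i-1$. The holonomy group is therefore $L^n$.

\subsection*{D. Limits of the argument}
Compactness of $N$ was used only in (W1) and in integrating the Lie algebra. The latter can be done for any complete $N$, by the theorem of Palais \cite{Pa} on finite-dimensional Lie algebras generated by complete vector fields. Wilking's proof that the dual foliation is Riemannian needs only that its leaves be complete. So the Main Theorem holds for every complete $N$ whose dual leaves are complete.

We do not know whether $\Hol(\pi)$ must have compact closure, or whether $F$ must have a $K$-invariant metric of nonnegative curvature. Finally, the metric on the base is prescribed throughout. The theorem does not decide whether the total spaces in part B admit nonnegative curvature in some other way.

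\end{document}
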